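\documentclass[12pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[right=3cm,left=3cm]{geometry}
\usepackage{hyperref}

\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Ff}{\mathbb{F}}
\newcommand{\Af}{\mathbb{A}_f}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bT}{\mathbf{T}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\nrd}{nrd}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\begin{document}

\title[Admissibility over arbitrary number fields]{On the admissibility of finite groups over arbitrary number fields}
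\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Galois theory, crossed products, admissibility, specializations, Shimura curves}

\begin{abstract}
Given a number field $k$, a finite group $G$ is called $k$-admissible if some division algebra with center $k$ is a $G$-crossed product. We prove that $G$ is admissible over every number field if and only if its Sylow subgroups are abelian of rank at most two. We also prove the number field analogue of Schacher's admissibility conjecture for all finite groups, over every number field containing $\sqrt{-1}$. Both results come from the local behaviour of specializations of four regular realizations of $\PSL_2(\Ff_p)$, at tame primes and at primes over $2$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Admissibility problems}

Given a number field $k$ and a finite group $G$, a \emph{$G$-extension} of $k$ is a Galois extension $L/k$ with group $G$. It is \emph{adequate} if $L$ is a maximal subfield of a finite dimensional division algebra with center $k$, and $G$ is \emph{$k$-admissible} if it has an adequate realization over $k$. Schacher \cite{Sch68} showed that adequacy is a local condition: every Sylow subgroup of $G$ must lie, up to conjugation, in the decomposition groups at two distinct primes of $k$. Admissibility is thus an inverse Galois problem with local conditions of Grunwald type.

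The Sylow subgroups of a $\Qq$-admissible group are metacyclic, and \emph{Schacher's conjecture} predicts the converse. Over other number fields, roots of unity have to be taken into account. We say that $G$ satisfies \emph{Liedahl's condition} over $k$ (cf.\ \cite{Lie94}) if each Sylow subgroup of $G$ has generators $x,y$ such that
\begin{equation}\label{eq:liedahl}
x^{-1}yx=y^t \quad\text{and}\quad \sigma_{t,n}\ \text{fixes}\ k\cap\Qq(\mu_n).
\end{equation}
Here $n$ is the order of $y$, and $\sigma_{t,n}$ is the automorphism of $\Qq(\mu_n)$ raising $n$-th roots of unity to the power $t$. The analogue of Schacher's conjecture over $k$ is the first part of \cite[Question 1.2]{Nef13}:

\begin{question}\label{question}
Is every finite group which satisfies Liedahl's condition over $k$ admissible over $k$?
\end{question}

For solvable groups the answer is positive, by Sonn \cite{Son83} for $k=\Qq$ and by Neftin \cite{Nef13} in general. Demeio \cite{Dem26} has since solved the tame Grunwald problem for these groups. Non-solvable groups have mostly been treated one at a time; see, e.g., \cite{GS79,SS92,Fei04,KN18} and the list in \cite[\S1]{Nef13}. To our knowledge, only two non-abelian simple groups have been shown to be admissible over every number field: $A_5\cong\PSL_2(\Ff_5)$, by Gordon and Schacher \cite{GS79}, and $\PSL_2(\Ff_{11})$, by Feit \cite{Fei04}.

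\subsection{Main results}

\subsubsection{Background}\label{sec:background}

The closest earlier work is that of K\"onig, Legrand, and Neftin \cite{KLN19}. They determined decomposition groups of specializations of regular extensions of $k(T)$, at all but finitely many primes. They deduced that $\PSL_2(\Ff_p)$ and $\PGL_2(\Ff_p)$ are $k$-admissible if $p\equiv\pm3\pmod 8$ and $\sqrt{-1}\notin k$.

Some hypothesis on $k$ is inherent in that method. Given finitely many regular extensions, suppose that $k$ contains all their residue fields at branch points. Then, outside a fixed finite set of primes, all decomposition groups of all their specializations are cyclic \cite[Proposition 6.3]{KLN19}. We show that finitely many regular extensions can nevertheless serve all number fields, once primes from the exceptional set are used.

\subsubsection{Groups admissible over every number field}

Our first result is a complete classification.

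\begin{theorem}\label{thm:total}
A finite group is admissible over every number field if and only if all its Sylow subgroups are abelian of rank at most $2$.
\end{theorem}

\noindent
The same class of groups occurs in the theorem of Harbater, Hartmann, and Krashen \cite{HHK11} on admissibility over function fields of curves over $\mathbb{C}((t))$.

\subsubsection{Number fields containing $\sqrt{-1}$}

Our second result answers Question \ref{question} for all finite groups, over exactly the fields excluded in \S\ref{sec:background}.

\begin{theorem}\label{thm:schacher}
Let $k$ be any number field containing $\sqrt{-1}$. Then, every finite group which satisfies Liedahl's condition over $k$ is $k$-admissible.
\end{theorem}

\noindent
Theorem \ref{thm:general} is a common generalization of Theorem \ref{thm:schacher} and of the ``if'' part of Theorem \ref{thm:total}. Its main input is part (1) of the next result.

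\begin{theorem}\label{thm:psl}
Let $p\geq5$ be a prime number with $p\equiv\pm3\pmod8$.
\begin{itemize}
\item[(1)] The group $\PSL_2(\Ff_p)$ is admissible over every number field.
\item[(2)] The group $\PGL_2(\Ff_p)$ is admissible over a number field $k$ if and only if $\sqrt{-1}\notin k$ or $k$ has at least two primes over $2$.
\end{itemize}
\end{theorem}

Schacher's conjecture over $\Qq$ itself is not settled here. Nor is the second part of \cite[Question 1.2]{Nef13}, which asks for tamely ramified adequate extensions: over some fields, our construction depends on wild ramification.

\subsubsection{About the proof}

The $2$-Sylow subgroups of the group $\PSL_2(\Ff_p)$ in Theorem \ref{thm:psl} are Klein four-groups, and the other Sylow subgroups are cyclic. We thus need a realization with local degree divisible by $4$ at two primes. By \cite{KLN19}, we may assume $\sqrt{-1}\in k$.

We apply Shih's method of twisting by an Atkin--Lehner involution \cite{Shih74} (see also \cite{Cla07}) to four curves: $X_0(2)$, $X_0(6)$, and the Shimura curves of discriminants $10$ and $22$. Each of the last three yields a regular extension with a branch point of CM type. This branch point produces the required decomposition groups at tame primes, unless $k$ contains one of two explicit quadratic fields (\S\ref{sec:covers}).

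If all three curves fail, then $k$ contains a multiquadratic field of degree $16$. As $\Qq_2$ has only $8$ square classes, $k$ then has at least two primes over $2$. In this case we use $X_0(2)$, for which we find specializations whose wild inertia group is a Klein four-group at every prime over $2$, however large $k$ is (\S\ref{sec:wild}). Primes over $2$ were already used for individual groups, e.g., by Schacher and Sonn \cite{SS92} for $A_6$ and $A_7$. The new point is that the failure of the tame constructions forces two such primes to exist.

The passage to arbitrary groups (\S\ref{sec:groups}) follows ideas of Chillag and Sonn \cite{CS81} and of Neftin \cite{Nef13}.

\section{Notation and preliminaries}

We recall the facts we need on adequate extensions in \S\ref{sec:adequate}, on specializations in \S\ref{sec:spec}, and on Shimura curves in \S\ref{sec:shimura}. Number fields are viewed inside $\overline{\Qq}\subset\mathbb{C}$. For a finite group $G$ and a prime number $\ell$, we write $|G|_\ell$ for the order of an $\ell$-Sylow subgroup of $G$.

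\subsection{Adequate extensions}\label{sec:adequate}

\begin{theorem}[Schacher {\cite[\S2]{Sch68}}]\label{thm:criterion}
A $G$-extension $L/k$ of number fields is adequate if and only if, for each prime number $\ell$ dividing $|G|$, the local degree $[L_\fp:k_\fp]$ is divisible by $|G|_\ell$ for at least two primes $\fp$ of $k$.
\end{theorem}

By the Chebotarev density theorem, the condition at $\ell$ is automatic when the $\ell$-Sylow subgroups are cyclic. This is the case for all odd $\ell$ if $G$ is $\PSL_2(\Ff_p)$ or $\PGL_2(\Ff_p)$.

We also use the structure of tame local Galois groups \cite[Chapter VII, \S5]{NSW08}, in the following form.

\begin{lemma}\label{lem:tame}
Let $K$ be a non-archimedean local field whose residue field has $q$ elements, and let $\ell\nmid q$ be a prime number. A finite $\ell$-group is a Galois group over $K$ if and only if it has generators $x,y$ with $x^{-1}yx=y^q$.
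\end{lemma}

\subsection{Specializations}\label{sec:spec}

Let $Y\to\mathbb{P}^1$ be a Galois cover over a number field $k$, with $Y$ geometrically connected and with group $G$ acting on the right. Its \emph{specialization} at a non-branch point $t_0\in k$ is the splitting field over $k$ of the fiber at $t_0$. By Hilbert's irreducibility theorem, combined with weak approximation, the points $t_0$ at which the specialization has group $G$ are dense in any finite product of distinct completions of $k$.

Let $x\in\mathbb{P}^1(\overline\Qq)$ be a branch point, and $y\in Y(\overline\Qq)$ a point over it. The \emph{inertia group} $I_x$ is the stabilizer of $y$ in $G$. The \emph{decomposition group} $D_x$ consists of those $g\in G$ such that $y\cdot g=\sigma(y)$ for some $\sigma\in\Gal(\overline\Qq/k(x))$. The following is a special case of \cite[Theorem 4.6]{KLN19}.

\begin{theorem}[K\"onig--Legrand--Neftin]\label{thm:KLN}
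For every $\tau\in D_x$, some specialization of $Y\to\mathbb{P}^1$ is a $G$-extension of $k$ with decomposition group $\langle I_x,\tau\rangle$ at two distinct primes of $k$.
\end{theorem}

\subsection{Shimura curves}\label{sec:shimura}

Let $B$ be an indefinite quaternion algebra over $\Qq$, possibly $M_2(\Qq)$, with reduced norm $\nrd$. Let $\bG$ be the algebraic group of units of $B$ modulo scalars, and $\Af$ the ring of finite adeles of $\Qq$. Fix an isomorphism $B\otimes\mathbb{R}\cong M_2(\mathbb{R})$. For a compact open subgroup $V$ of $\bG(\Af)$, let $X_V$ be the canonical model over $\Qq$ of
\[
\bG(\Qq)\backslash\big((\mathbb{C}\setminus\mathbb{R})\times\bG(\Af)/V\big),
\]
with cusps added if $B=M_2(\Qq)$. The class of $(z,g)$ is denoted by $[z,g]$. We use four standard facts. See \cite{Del71} or \cite{Mil05} for the first three, and \cite{Shi75,MS81} for the last.

\begin{itemize}
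\item[(S1)] If $V'$ is an open normal subgroup of $V$, then $X_{V'}\to X_V$ is a Galois cover over $\Qq$ with group $V/V'$, acting by $[z,g]\cdot u=[z,gu]$.

\item[(S2)] The reduced norm identifies the set of geometric components of $X_V$ with
\[
\Af^\times/\big(\Qq_{>0}\cdot(\Af^\times)^2\cdot\nrd V\big),
\]
and $\Gal(\overline\Qq/\Qq)$ acts on this set by class field theory. In particular, let $\omega$ be the idele class character of a quadratic field $K$, and suppose that the kernel $V'$ of $\omega\circ\nrd$ on $V$ has index $2$. Then $X_{V'}\to X_V$ is the constant field extension by $K$.

\item[(S3)] Let $F\subset B$ be an imaginary quadratic field, $\bT\subset\bG$ the corresponding torus, and $z,\bar z$ the two fixed points of $F^\times$. The stabilizer of $z$ in $\bG(\Qq)$ is $\bT(\Qq)$. The point $[z,1]$ is algebraic, and $\sigma[z,1]=[z,a]$ for $\sigma\in\Gal(\overline\Qq/F)$. Here $a\in\bT(\Af)$ is the image of a finite idele of $F$ which corresponds to $\sigma$ under the suitably normalized Artin map.

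\item[(S4)] Complex conjugation acts by $[z,g]\mapsto[\bar z,g]$. If $B$ is a division algebra and $V$ is the image of the adelic unit group of a maximal order, then $X_V$ has no real point.
\end{itemize}

\section{Decomposition groups at CM branch points}\label{sec:covers}

In \S\S\ref{sec:covers}--\ref{sec:proof}, we fix a prime number $p\geq5$ with $p\equiv\pm3\pmod8$, so that $2$ is not a square modulo $p$. Set $p^*:=(-1)^{(p-1)/2}p$.

\subsection{Four regular extensions}\label{sec:construction}

Let $(\Delta,N)$ be one of the pairs
\[
(1,2),\qquad(1,6),\qquad(10,1),\qquad(22,1),
\]
and assume that $p$ does not divide the even integer $M:=\Delta N$. Let $B$ be the indefinite quaternion algebra of discriminant $\Delta$, and $\cO\subset B$ an Eichler order of level $N$, taken to be the standard one if $\Delta=1$.

Let $U_0$ and $U$ be the images in $\bG(\Af)$ of $\widehat\cO^\times$ and of the normalizer of $\widehat\cO$, respectively. The parities of the valuations $v_q(\nrd u_q)$, for the primes $q\mid M$, identify $U/U_0$ with the Atkin--Lehner group $\prod_{q\mid M}\Zz/2\Zz$. The component of $U$ at $p$ is $\PGL_2(\Zz_p)$. Reduction modulo $p$ therefore gives a homomorphism
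\[
\pi:U\longrightarrow\PGL_2(\Ff_p),
\]
which is already surjective on $U_0$. Define two characters $U\to\{\pm1\}$ by
\[
\alpha(u):=\left(\frac{\det\pi(u)}{p}\right),\qquad
\beta(u):=\prod_{q\mid M}\left(\frac qp\right)^{v_q(\nrd u_q)}.
\]
The character $\alpha$ is non-trivial on $U_0$. The character $\beta$ is trivial on $U_0$, but not on $U$, since $2\mid M$. Set
\[
X:=X_{U_0},\quad X^*:=X_U,\quad X':=X_{\ker\beta},\quad C:=X_{\ker\alpha},\quad Y:=X_{\ker\pi}.
\]
Thus $X$ is $X_0(2)$, $X_0(6)$, or the Shimura curve of discriminant $10$ or $22$. These four curves are geometrically connected of genus $0$; see, e.g., \cite{Voi09}. By (S1), the covers $Y\to X^*$ and $Y\to C$ are Galois over $\Qq$, with groups $\PGL_2(\Ff_p)$ and $\PSL_2(\Ff_p)$, respectively. The next lemma is the adelic form of Shih's argument \cite{Shih74}.

\begin{lemma}\label{lem:twist}
{\rm(1)} The curve $Y$ is geometrically connected.

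\noindent{\rm(2)} If $\Qq(X')=\Qq(X^*)(\sqrt f)$, then $\Qq(C)=\Qq(X^*)(\sqrt{p^*f})$.
\end{lemma}

\begin{proof}
Let $\omega$ be the idele class character of $\Qq(\sqrt{p^*})$. On $\Zz_p^\times$ it is the Legendre symbol. At a prime $q\neq p$ it is unramified, and $\omega_q(q)=\left(\frac qp\right)$.

Since $\Af^\times=\Qq_{>0}\times\widehat\Zz^\times$, the quotient of $\Af^\times$ by $\Qq_{>0}\cdot(\Af^\times)^2\cdot\prod_{q\ne p}\Zz_q^\times$ has order $2$, with $\omega$ as its non-trivial character. The reduced norms of elements of $\ker\pi$ include $\prod_{q\neq p}\Zz_q^\times$, and also a uniformizer at $2$, on which $\omega$ is $-1$. So (1) follows from (S2).

The local description of $\omega$ also gives $\omega\circ\nrd=\alpha\beta$ on $U$. By (S2), the double cover of $X^*$ attached to $\alpha\beta$ is obtained by adjoining $\sqrt{p^*}$. This proves (2).
\end{proof}

\subsection{Statement of Proposition \ref{prop:tame}}

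Assume now that $M=2\ell$, with $\ell\in\{3,5,11\}$. Exactly one of $\ell$ and $2\ell$ is a square modulo $p$; denote it by $d=d_\ell$. Define an integer $e=e_\ell$ and a field $\Omega$ by the following table.
\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{c|c|c|c|c}
(\Delta,N)&d&\Omega&e&-de\ \text{modulo squares}\\ \hline
(1,6)&3&\Qq(\sqrt{-3})&1&-3\\
(1,6)&6&\Qq(\sqrt2,\sqrt{-3})&2&-3\\
(10,1)&5&\Qq(\sqrt{-1},\sqrt5)&-1&5\\
(10,1)&10&\Qq(\sqrt{-2},\sqrt5)&-2&5\\
(22,1)&11&\Qq(\sqrt{-11})&-11&1\\
(22,1)&22&\Qq(\sqrt2,\sqrt{-11})&-11&2
\end{array}
\]

\begin{proposition}\label{prop:tame}
Let $\ell\in\{3,5,11\}$ be different from $p$, and let $k$ be a number field in which neither $-d_\ell$ nor $-d_\ell e_\ell p^*$ is a square. Then, $\PSL_2(\Ff_p)$ is $k$-admissible.
\end{proposition}

\subsection{Proof of Proposition \ref{prop:tame}}

We apply Theorem \ref{thm:KLN} to $Y\to C$, after three preparatory steps.

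\subsubsection{Step I}

We show that $C\cong\mathbb{P}^1$ over $\Qq$.

The cover $X\to X^*$ has group $\Zz/2\Zz\times\Zz/2\Zz$, and $X$ has genus $0$. By the Riemann--Hurwitz formula, it has three branch points. Their inertia generators have product $1$, so they are the three distinct involutions. The group $\Gal(\overline\Qq/\Qq)$ permutes the branch points and preserves their inertia groups. Hence, \emph{all three branch points are $\Qq$-rational}.

The curve $X'$ is a quotient of $X$, so $X'\to X^*$ is a double cover of curves of genus $0$, branched at two of these three points. By Lemma \ref{lem:twist}, the same is true of $C\to X^*$. The unique point of $C$ over either branch point is $\Qq$-rational, and so $C\cong\mathbb{P}^1$.

\subsubsection{Step II}

We construct a branch point $x$ of $Y\to C$ with $\Qq(x)=\Qq(\sqrt{ep^*})$.

There is an element $w\in\cO$ which normalizes $\cO$ and satisfies $w^2=-d$. If $\Delta=1$, take the Atkin--Lehner matrix
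\[
w=\begin{pmatrix}3&-2\\6&-3\end{pmatrix}\ \ (d=3),\qquad
w=\begin{pmatrix}0&-1\\6&0\end{pmatrix}\ \ (d=6).
\]
If $\Delta>1$, neither $2$ nor $\ell$ splits in $\Qq(\sqrt{-d})$, so $B$ contains a square root $w$ of $-d$. As the maximal orders of $B$ are conjugate, we may take $w\in\cO$. This element is a unit at the primes not dividing $\Delta$, and at the other primes the local maximal order is unique. So $w$ normalizes $\cO$.

Set $F:=\Qq(w)$, and let $z$ be the fixed point of $w$ in the upper half-plane. Denote the class $[z,1]$ on $Y$, $C$, $X$, $X^*$ by $y$, $x$, $P$, $x^*$, respectively. We have $w\in U$ and $[z,w]=[w^{-1}z,1]=[z,1]$.

The reduction of $w$ modulo $p$ has trace $0$, and its determinant $d$ is a square. So $\pi(w)$ is an involution in $\PSL_2(\Ff_p)$ which fixes $y$. Thus $x$ is a branch point of $Y\to C$, and
\begin{equation}\label{eq:inertia}
\pi(w)\in I_x.
\end{equation}

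Similarly, $w$ fixes $P$ and is non-trivial in $U/U_0$. So $x^*$ is a branch point of $X\to X^*$, and it is $\Qq$-rational by Step I. The fiber of $X$ at $x^*$ consists of two points, whence $[\Qq(P):\Qq]\leq2$. We claim that
\begin{equation}\label{eq:QP}
\Qq(P)=\Qq(\sqrt e).
\end{equation}

By (S3), the field $F(P)$ is the ring class field of the order $R:=\cO\cap F$, which contains $\Zz[\sqrt{-d}]$. If $d=3$, then $R$ has discriminant $-3$ or $-12$, and so has class number $1$. If $d=11$, then $\cO\otimes\Zz_2$ contains all integral elements of $B\otimes\Qq_2$, so $R$ is maximal, again of class number $1$. In the other four cases, $\Zz[\sqrt{-d}]$ is maximal of class number $2$, and the ring class field is the genus field. In all cases, $F(P)=\Omega$.

If $\Delta=1$, then $z=(3+\sqrt{-3})/6$ or $z=\sqrt{-6}/6$. Thus $-\bar z\equiv z$ modulo $\Zz$, and $P$ is a real point of $X_0(6)$. If $\Delta>1$, then $P$ is not real, by (S4). In each row of the table, $\Qq(\sqrt e)$ is the only field of degree at most $2$ which generates $\Omega$ over $F$ and is real, or non-real, as required. This proves \eqref{eq:QP}.

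Finally, $\beta(w)=\left(\frac dp\right)=1$, so $X'=X/\langle w\rangle$. Hence, $X'\to X^*$ is unramified at $x^*$, and the two points over $x^*$ have field of definition $\Qq(\sqrt e)$. By part (2) of Lemma \ref{lem:twist}, we get $\Qq(x)=\Qq(\sqrt{ep^*})$.

\subsubsection{Step III}

Let $\sigma\in\Gal(\overline\Qq/\Qq)$ fix $x$ and act non-trivially on $\sqrt{-d}$. We show that $\sigma(y)=y\cdot\tau$ for some $\tau\in\PSL_2(\Ff_p)$ such that $\langle\pi(w),\tau\rangle$ is a Klein four-group.

By the Skolem--Noether theorem, there is $b\in B^\times$ with $bwb^{-1}=-w$. This element permutes $z$ and $\bar z$ and does not lie in $F$, so $bz=\bar z$. Write $\sigma=c\,\sigma'$, where $c$ is complex conjugation and $\sigma'$ fixes $\sqrt{-d}$. By (S3) and (S4), there is $a\in\bT(\Af)$ such that
\[
\sigma(y)=c[z,a]=[\bar z,a]=[z,b^{-1}a].
\]
As $\sigma$ fixes $x$, the points $[z,b^{-1}a]$ and $[z,1]$ have the same image in $C$. So there is an element $\gamma$ of the stabilizer $\bT(\Qq)$ of $z$ such that $u:=\gamma b^{-1}a$ lies in $\ker\alpha$. Then
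\[
\sigma(y)=[z,u]=y\cdot\tau,\qquad\text{where }\tau:=\pi(u)\in\PSL_2(\Ff_p).
\]

The component $u_p$ is represented by a matrix in $\GL_2(\Zz_p)$ which anticommutes with $w$. Its reduction modulo $p$ therefore has trace $0$, and is not a scalar multiple of the reduction of $w$. Thus $\tau$ is an involution which commutes with $\pi(w)$ and differs from it, as claimed.

\subsubsection{Conclusion}

The hypothesis on $k$ says that $\sqrt{-d}$ is not in $k(\sqrt{ep^*})$, which is $k(x)$ by Step II. So we may take $\sigma\in\Gal(\overline\Qq/k(x))$ in Step III, and then $\tau\in D_x$. By \eqref{eq:inertia}, the order of $\langle I_x,\tau\rangle$ is divisible by $4$.

By Lemma \ref{lem:twist} and Step I, Theorem \ref{thm:KLN} applies to $Y\to C$ over $k$. It gives a $\PSL_2(\Ff_p)$-extension of $k$ with local degree divisible by $4$ at two primes. Since $|\PSL_2(\Ff_p)|_2=4$, this extension is adequate by Theorem \ref{thm:criterion}. \qed

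\section{Wild ramification in specializations}\label{sec:wild}

This section uses the remaining pair $(\Delta,N)=(1,2)$ to prove the following.

\begin{proposition}\label{prop:wild}
Let $k$ be a number field.
\begin{itemize}
\item[(1)] If $\sqrt{-1}\in k$, there is a $\PSL_2(\Ff_p)$-extension of $k$ whose ramification index is divisible by $4$ at every prime over $2$.
\item[(2)] There is a $\PGL_2(\Ff_p)$-extension of $k$ whose ramification index is divisible by $8$ at every prime over $2$.
\end{itemize}
\end{proposition}

\subsection{Elliptic curves over $2$-adic fields}

We need a condition on the $j$-invariant which forces a large inertia group, uniformly in the ground field. Computing this group from the $3$-division polynomial is classical; cf.\ \cite{Kra90}.

\begin{lemma}\label{lem:elliptic}
Let $K/\Qq_2$ be a finite extension whose normalized valuation $v$ satisfies $v(2)\geq2$. Let $A/K$ be an elliptic curve with invariant $j\neq0$ such that $v(1-1728/j)=1$. Then, the image of the inertia group of $K$ in $\PGL(A[p])$ has order divisible by $4$.
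\end{lemma}

\begin{proof}
As $v(j)=v(1728)\geq0$, the curve $A$ has potentially good reduction. By \cite[\S2]{ST68}, the inertia group has a finite quotient $\Phi$ through which it acts faithfully on $A[q]$, for every odd prime number $q$. This action has determinant $1$, and $-1$ is the only involution of $\SL_2(\Ff_q)$. So the image of $\Phi$ in $\PGL(A[q])$ has order $|\Phi|/\gcd(2,|\Phi|)$, independently of $q$. It therefore suffices to treat $q=3$.

Let $K'$ be the maximal unramified extension of $K$. Write $A$ as $y^2=x^3+ax+b$, where $a\neq0$. The abscissas $x_1,\dots,x_4$ of the points of order $3$ are the roots of
\[
Z^4+2aZ^2+4bZ-a^2/3.
\]
The image of inertia in $\PGL(A[3])$ is the Galois group of $L:=K'(x_1,\dots,x_4)$ over $K'$.

The field $K'$ contains a primitive cube root of unity $\zeta$. By Hensel's lemma, it also contains a unit $\gamma$ with residue $1$ such that $\gamma^3=1728/j$. Since $1-\zeta\gamma$ and $1-\zeta^2\gamma$ are units, $\varpi:=1-\gamma$ is a uniformizer.

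We have $4a^3+27b^2=4a^3\gamma^3$. Hence, the cubic resolvent with roots $(x_1+x_i)^2$, $i=2,3,4$, is
\[
Z^3+4aZ^2+\tfrac{16}{3}a^2Z-16b^2=\left(Z+\tfrac{4a}{3}\right)^3-\left(\tfrac{4a\gamma}{3}\right)^3.
\]
Its roots $-\frac{4a}{3}(1-\zeta^m\gamma)$, $m=0,1,2$, are thus squares in $L$. Multiplying them in pairs shows that
\[
(1-\gamma)(1-\zeta\gamma)\qquad\text{and}\qquad(1-\zeta\gamma)(1-\zeta^2\gamma)=3-3\varpi+\varpi^2
\]
are squares in $L$.

The first element has valuation $1$. The second is congruent to $1+\varpi$ modulo $\varpi^2$, because $v(2)\geq2$. It is not a square in $K'$, since a square with residue $1$ is congruent to $1$ modulo $\varpi^2$. The two elements are therefore independent modulo squares of $K'$, and $4$ divides $[L:K']$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:wild}}

We keep the notation of \S\ref{sec:construction}, with $(\Delta,N)=(1,2)$, so that $X'=X=X_0(2)$. This curve has a classical coordinate $t$ for which $j=(t+16)^3/t$ and the Atkin--Lehner involution is $t\mapsto2^{12}/t$. In terms of $r:=-t/64$, the involution is $r\mapsto1/r$, and
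\begin{equation}\label{eq:j}
j=\frac{64(4r-1)^3}{r},\qquad 1-\frac{1728}{j}=\frac{(r-1)(8r+1)^2}{(4r-1)^3}.
\end{equation}
Thus $\Qq(X^*)=\Qq(h)$, where $h:=(r-1)^2/r$, and $\Qq(X)=\Qq(h,\sqrt{h(h+4)})$. By Lemma \ref{lem:twist},
\begin{equation}\label{eq:C}
\Qq(C)=\Qq\big(h,\sqrt{p^*h(h+4)}\big).
\end{equation}

The pullback of $Y\to X^*$ to $X$ is $X_{U_0\cap\ker\pi}\to X$. In modular terms, this cover adds a basis of the $p$-torsion, up to scalars. So, at a point of $X(K)$ with $j\neq0,1728,\infty$, its fiber is the torsor of projective bases of $A[p]$, for any elliptic curve $A/K$ with that invariant. Together with \eqref{eq:j} and Lemma \ref{lem:elliptic}, this gives:

\medskip

\noindent
($*$) \textit{Let $K/\Qq_2$ be finite with $v(2)\geq2$, and let $r_0\in K$ satisfy $v(r_0-1)=1$. If $h(r_0)$ is not a branch point of $Y\to X^*$, then the splitting field of the fiber of $Y$ at $h(r_0)$ has ramification index divisible by $4$ over $K$.}

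\medskip

(1) Let $\theta,\theta'$ be the algebraic integers $(1\pm\sqrt{p^*})/2$. For an indeterminate $s$, the substitution $r=(1+s\theta)/(1+s\theta')$ gives
\[
h=\frac{p^*s^2}{1+s+\theta\theta's^2},\qquad h+4=\frac{(s+2)^2}{1+s+\theta\theta's^2}.
\]
So $\Qq(s)$ is a quadratic extension of $\Qq(h)$ in which $p^*h(h+4)$ is a square. By \eqref{eq:C}, $s$ is a coordinate on $C$.

As recalled in \S\ref{sec:spec}, we can choose $s_0\in k$ which is a uniformizer at every prime over $2$, and at which the specialization $L/k$ of $Y\to C$ has group $\PSL_2(\Ff_p)$. We may also assume that its image $h_0$ is not a branch point of $Y\to X^*$. Then $L$ is also the splitting field of the fiber of $Y$ at $h_0$.

Let $\fp$ be a prime over $2$, and set $K:=k_\fp(\sqrt{p^*})$. This field is unramified over $k_\fp$, as $p^*\equiv1\pmod4$, and $v(2)\geq2$, as $\sqrt{-1}\in K$. The element $r_0:=(1+s_0\theta)/(1+s_0\theta')$ of $K$ satisfies
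\[
h(r_0)=h_0,\qquad r_0-1=\frac{s_0\sqrt{p^*}}{1+s_0\theta'}.
\]
Hence, $v(r_0-1)=1$, and ($*$) shows that the ramification index of $L/k$ at $\fp$ is divisible by $4$.

\smallskip

(2) Choose a non-branch point $h_0\in k$ which is a uniformizer at every prime over $2$, and at which the specialization $L/k$ of $Y\to X^*$ has group $\PGL_2(\Ff_p)$. Let $\fp$ be a prime over $2$, and set $K:=k_\fp(r_0)$, where $h(r_0)=h_0$.

The element $r_0-1$ is a root of the Eisenstein polynomial $Z^2-h_0Z-h_0$. So $K/k_\fp$ is a ramified quadratic extension with uniformizer $r_0-1$, and in particular $v(2)\geq2$ in $K$. By ($*$), the ramification index of $LK/K$ is divisible by $4$. That of $LK/k_\fp$ is thus divisible by $8$.

Now $K=k_\fp(\sqrt{h_0(h_0+4)})$, while $L$ contains $\sqrt{p^*h_0(h_0+4)}$ by \eqref{eq:C}. Hence, $LK=L_\fp(\sqrt{p^*})$ is unramified over $L_\fp$, and the ramification index of $L_\fp/k_\fp$ is divisible by $8$ as well. \qed

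\section{Proof of Theorem \ref{thm:psl}}\label{sec:proof}

Let $k$ be a number field. If $\sqrt{-1}\notin k$, both groups are $k$-admissible by \cite[Theorem 5.3]{KLN19}. Assume from now on that $\sqrt{-1}\in k$.

\subsection{The group $\PSL_2(\Ff_p)$}

The cases $p=5$ and $p=11$ are the theorems of \cite{GS79} and \cite{Fei04}, so assume $p\neq5,11$. By Proposition \ref{prop:tame}, we may assume that, for each $\ell\in\{3,5,11\}$, one of $-d_\ell$ and $-d_\ell e_\ell p^*$ is a square in $k$. By the table, $k$ then contains square roots of three integers
\[
c_3\in\{-3,-6,-3p^*\},\qquad c_5\in\{-5,-10,5p^*\},\qquad c_{11}\in\{-11,-22,p^*,2p^*\}.
\]

The classes of $-1,c_3,c_5,c_{11}$ in $\Qq^\times/(\Qq^\times)^2$ are independent. Indeed, only $c_3$ has odd valuation at $3$, only $c_5$ has odd valuation at $5$, and $c_{11}$ has odd valuation at $11$ or at $p$.

So $k$ contains a Galois extension of $\Qq$ with group $(\Zz/2\Zz)^4$. Its decomposition group at $2$ has order at most $|\Qq_2^\times/(\Qq_2^\times)^2|=8$. Hence, $k$ has at least two primes over $2$, and the extension in part (1) of Proposition \ref{prop:wild} is adequate by Theorem \ref{thm:criterion}.

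\subsection{The group $\PGL_2(\Ff_p)$}

Its $2$-Sylow subgroups are dihedral of order $8$. If $k$ has two primes over $2$, the extension in part (2) of Proposition \ref{prop:wild} is adequate.

Conversely, suppose that $k$ has only one prime over $2$ and that the group is $k$-admissible. By Theorem \ref{thm:criterion}, the dihedral group of order $8$ is then a Galois group over a finite extension $K$ of $k_\fp$, for some prime $\fp$ not lying over $2$. As $\sqrt{-1}\in K$, the residue field of $K$ has cardinality $1$ modulo $4$. By Lemma \ref{lem:tame}, every Galois group of exponent $4$ over $K$ is abelian, a contradiction. \qed

\section{Application to arbitrary finite groups}\label{sec:groups}

We state and prove a general admissibility theorem in \S\ref{sec:general}, and derive Theorems \ref{thm:total} and \ref{thm:schacher} from it in \S\ref{sec:end}. Below, a $2$-group is said to be of \emph{maximal class} if it is dihedral, semidihedral, or generalized quaternion, of order at least $8$.

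\subsection{A general admissibility theorem}\label{sec:general}

\begin{theorem}\label{thm:general}
Let $k$ be a number field, and $G$ a finite group satisfying Liedahl's condition over $k$. If the $2$-Sylow subgroups of $G$ are not of maximal class, then $G$ is $k$-admissible.
\end{theorem}

The non-solvable groups concerned are described by the next lemma. It belongs to the structure theory of \cite{CS81}; we include a proof for convenience.

\begin{lemma}\label{lem:structure}
Let $G$ be a non-solvable finite group with metacyclic Sylow subgroups, whose $2$-Sylow subgroups are not of maximal class. Then, $G\cong H\times\PSL_2(\Ff_p)$, where $H$ has odd order and $p\geq5$ is a prime number with $p\equiv\pm3\pmod8$.
\end{lemma}

\begin{proof}
A metacyclic $2$-Sylow subgroup of a non-solvable group is either of maximal class or a Klein four-group \cite{Maz67}; see also \cite{CS81}. We are in the second case.

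Let $H$ be the largest normal subgroup of $G$ of odd order. It is solvable, by the Feit--Thompson theorem. By the Gorenstein--Walter theorem \cite{GW65}, $G/H$ lies between $\PSL_2(\Ff_q)$ and its automorphism group, for a prime power $q=p^f>3$ with $q\equiv\pm3\pmod8$. This congruence forces $f$ to be odd, and $f\leq2$ since the $p$-Sylow subgroups are metacyclic. So $q=p$. As $8\nmid|G|$, we get $G/H\cong S:=\PSL_2(\Ff_p)$.

Let $\Gamma$ be the last term of the derived series of $G$. It is perfect, and $G=H\Gamma$. A chief factor of $G$ inside $H$ is a section of a Sylow subgroup, so it is isomorphic to $\Ff_\ell^m$ with $\ell$ odd and $m\leq2$. The image of $\Gamma$ in $\GL_m(\Ff_\ell)$ is perfect. It therefore lies in $\SL_m(\Ff_\ell)$, and has at most one involution. Its $2$-Sylow subgroups, being quotients of a Klein four-group, thus have order at most $2$. So this image does not have $S$ as a composition factor. It is then solvable, and hence trivial.

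The automorphisms of $H$ which preserve a given normal series and act trivially on its factors form a solvable group. Hence, $\Gamma$ centralizes $H$. The subgroup $\Gamma\cap H$ is then central in the perfect group $\Gamma$, so it is a quotient of the Schur multiplier of $S$, which has order $2$. Since $|H|$ is odd, $\Gamma\cap H$ is trivial, and $G=H\times\Gamma\cong H\times S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
For solvable $G$, this follows from \cite[Theorem 1.3]{Nef13}. Otherwise, write $G=H\times S$ as in Lemma \ref{lem:structure}. By Theorem \ref{thm:psl}, there is an adequate $S$-extension $L/k$.

For each prime number $\ell$ dividing $|H|$, we define a set $\Sigma_\ell$ of primes of $k$, not dividing $|G|$ and unramified in $L$, together with a Galois extension $E^{(\fp)}/k_\fp$ for each $\fp\in\Sigma_\ell$.

\begin{itemize}
\item Suppose $\ell\nmid|S|$. Let $t$ and $n$ be as in \eqref{eq:liedahl} for an $\ell$-Sylow subgroup of $G$, which is also one of $H$. Let $\Sigma_\ell$ consist of those primes whose norm is congruent to $t$ modulo $n$. This set has positive density, because $\sigma_{t,n}$ extends to an element of $\Gal(k(\mu_n)/k)$. By Lemma \ref{lem:tame}, we can choose $E^{(\fp)}/k_\fp$ with this Sylow subgroup as its Galois group.

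\item Suppose $\ell\mid|S|$. The $\ell$-Sylow subgroups of $H$ and of $S$ are non-trivial, and their product has two generators, so both are cyclic. Let $\Sigma_\ell$ consist of those primes which split totally in $k(\mu_{|H|})$ and whose Frobenius in $L/k$ has order $|S|_\ell$. As $S$ is perfect, these two fields are linearly disjoint over $k$, so $\Sigma_\ell$ has positive density. Let $E^{(\fp)}$ be obtained by adjoining an $|H|_\ell$-th root of a uniformizer. It is cyclic and totally ramified over $k_\fp$.
\end{itemize}

In both cases, $\Gal(E^{(\fp)}/k_\fp)$ is isomorphic to an $\ell$-Sylow subgroup of $H$, and
\begin{equation}\label{eq:degree}
|G|_\ell\ \text{ divides }\ [L_\fp E^{(\fp)}:k_\fp].
\end{equation}

The primes $\fp$ with $k_\fp=\Qq_q$, where $q$ is the residue characteristic, have density $1$. Choose two of them in each $\Sigma_\ell$, so that all chosen primes have distinct residue characteristics. By Neukirch's theorem \cite{Neu79}, for a solvable group of odd order, any finitely many Galois extensions of distinct completions of $\Qq$, with groups embedding into it, are the completions of a single realization over $\Qq$. So there is an $H$-extension $E/\Qq$ whose completion below each chosen prime $\fp$ is $E^{(\fp)}$.

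The local degrees show that $|H|_\ell$ divides $[Ek:k]$ for every $\ell$. Hence, $Ek/k$ is still an $H$-extension. Since $H$ is solvable and $S$ is non-abelian simple, $LE/k$ is a $G$-extension. It satisfies the condition of Theorem \ref{thm:criterion} at the prime numbers dividing $|H|$ by \eqref{eq:degree}, and at the others because $L/k$ is adequate.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:total} and \ref{thm:schacher}}\label{sec:end}

\begin{proof}[Proof of Theorem \ref{thm:total}]
Suppose that the Sylow subgroups of $G$ are abelian of rank at most $2$. They satisfy \eqref{eq:liedahl} with $t=1$ over every number field, and are not of maximal class. So Theorem \ref{thm:general} applies.

The converse is the standard local argument. Suppose that $G$ is admissible over every number field, and let $P$ be a non-trivial $\ell$-Sylow subgroup. The field $k:=\Qq(\mu_{|P|})$ has only one prime over $\ell$. By Theorem \ref{thm:criterion}, $P$ is thus a Galois group over a finite extension $K$ of $k_\fp$, for some prime $\fp$ not lying over $\ell$. The residue field of $K$ has cardinality $1$ modulo $|P|$. By Lemma \ref{lem:tame}, $P$ is generated by two commuting elements.
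\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:schacher}]
Let $P=\langle x,y\rangle$ be a $2$-Sylow subgroup of $G$, with $t$ and $n$ as in \eqref{eq:liedahl}. If $n\leq2$, then $P$ is abelian. If $n\geq4$, then $\sigma_{t,n}$ fixes $\sqrt{-1}$, so $t\equiv1\pmod4$. In either case, every quotient of $P$ of exponent dividing $4$ is abelian. A $2$-group of maximal class has a non-abelian quotient of order $8$, which has exponent $4$. Hence, $P$ is not of maximal class, and Theorem \ref{thm:general} applies.
\end{proof}

\end{document}
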